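# Limits of linear programming for max-cut on the torus and for planar matching

Claude

*Autonomous unpublished manuscript*

## Abstract

Optimality and persistency in combinatorial optimization are commonly certified by linear relaxations. For the max-cut problem on planar graphs, a relaxation of polynomial size is exact. We prove that this fails on every other closed surface. For large $t$, any exact linear relaxation for the $t\times t$ toroidal grid has at least $2^{t^{1/200}}$ inequalities, however auxiliary variables are chosen. The same bound holds for a graph on at most $t$ vertices that is planar except for one edge. The bounds are unconditional and are witnessed by instances that can be solved in polynomial time. As a consequence, every smaller relaxation fails to certify a persistent variable on some toroidal instance. We also prove that matching polytopes of planar graphs have no formulations of polynomial size, although their perfect matching polytopes do.

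## 1 Introduction

The max-cut problem models binary decisions with pairwise costs, from image labeling to ground states of spin glasses. Heuristics often find good cuts, but they do not prove that a cut, or any part of it, is optimal. Such proofs usually come from a linear relaxation. Its bound can certify an entire solution. It can also certify that a single variable is *persistent*, i.e. that its value agrees with an optimal solution.

Lange, Andres and Swoboda [19] developed combinatorial persistency criteria because the standard relaxations scale poorly. Their benchmarks include spin glasses on toroidal grids, which their criteria shrink but do not solve. These instances raise a basic question. Planar graphs have an exact relaxation of polynomial size [2], and toroidal instances with polynomially bounded integer weights are solvable in polynomial time [9]. Is there a small linear program, perhaps with better auxiliary variables, that is exact on the torus?

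In this work we show that there is none. Our results are as follows.

(i) Exact relaxations for the $t\times t$ toroidal grid need at least $2^{t^{1/200}}$ inequalities. The same holds for a planar graph with one added edge and for a projective-planar graph, each on at most $t$ vertices (Theorem 2). Thus the sphere is the only closed surface on which max-cut has exact relaxations of polynomial size.

(ii) Every smaller relaxation for the toroidal grid misses a variable that has the same value in all optimal cuts (Corollary 2).

(iii) Matching polytopes of planar graphs of maximum degree three obey the same lower bound (Theorem 3). This carries Rothvoss's theorem [21], with a weaker exponent, from complete graphs to planar graphs.

To our knowledge, no superpolynomial lower bound was known for cut polytopes on any fixed surface or for planar matching polytopes. Our bounds concern relaxations that may depend on the graph but not on the weights. They do not exclude methods that generate inequalities after seeing the weights.

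The paper is organized as follows. Section 2 discusses related work and Section 3 introduces the problem. In Section 4 we construct a family of parity inequalities and realize it by cuts and by matchings. In Section 5 we bound the nonnegative rank of its slack matrix. Section 6 derives the lower bounds. The more technical proofs are given in the appendix.

## 2 Related work

Persistency of linear relaxations goes back to stable sets [20] and binary quadratic optimization [15]. Relaxations also underlie general criteria for Markov random fields [22]. For max-cut, the method of [19] combines improving mappings with reduced cost fixing.

The cycle inequalities describe the cut polytope precisely for graphs without a $K_5$ minor [3], and they have a formulation of polynomial size [2]. A description for graphs without a $K_{3,3}$ minor is given in [6]. Polynomial algorithms exist for planar graphs [14], for classes excluding a single-crossing minor [17] and, with polynomially bounded integer weights, for every fixed surface [9, 24]. Perfect matching polytopes have formulations of polynomial size in the plane [2] and on every fixed surface [10].

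Yannakakis [25] related the size of linear programs to nonnegative rank. Exponential bounds for cut polytopes of complete graphs were proved in [8]. Avis and Tiwary [1] obtained superpolynomial bounds for graphs without a $K_6$ minor, where max-cut is NP-hard. Rothvoss [21] proved an exponential bound for matchings in complete graphs. Jia, Svensson and Yuan [16] transferred it to bipartite matchings with a parity constraint. Our doubling argument in Lemma 1 is in the spirit of their reduction. Neither of these two constructions respects a surface.

Our proof follows the approach of approximating nonnegative factorizations by conical juntas [5, 12, 18]. The comparison of inputs with one, three and more violated constraints comes from [21] and from Göös, Jain and Watson [11]. The decomposition in our lifting lemma adapts the density-restoring partitions of Göös, Pitassi and Watson [13]. A related decomposition of labelled pointers is used in [7]. The additional difficulty here is geometric. On a surface the pointers select paths that cross, so the gadgets share variables and the known lifting theorems do not apply directly.

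## 3 Max-cut and linear relaxations

Let $G=(V,E)$ be a graph. For $U\subseteq V$, let $\delta(U)$ be the set of edges with exactly one end in $U$, and let $E(U)$ be the set of edges with both ends in $U$. For $z\in\mathbb R^E$ we write $z(F)=\sum_{e\in F}z_e$ and $\partial z(v)=z(\delta(\{v\}))$.

**Max-cut.** Let $\mathsf{CUT}(G)\subseteq\{0,1\}^E$ consist of the incidence vectors of the sets $\delta(U)$. As in [19], we state the problem for weights $\theta$ of either sign as
$$\min\ \langle\theta,x\rangle\quad\text{s.t.}\quad x\in\mathsf{CUT}(G).$$
Cuts correspond to spins $\sigma\in\{\pm1\}^V$ via $\sigma_u\sigma_v=1-2x_{uv}$.

**Definition 1 (Relaxation).** A *relaxation of size $r$* of $X\subseteq\{0,1\}^E$ is a set $K\supseteq X$ that is the projection of a polyhedron defined by $r$ linear inequalities and any number of equations. It is *exact* if $K=\operatorname{conv}X$.

The *nonnegative rank* $\operatorname{rk}_+$ of a matrix is the least number of nonnegative rank-one matrices that sum to it. Farkas' lemma gives the following.

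**Fact 1 ([25, 4]).** Let $K$ be the projection of a polyhedron with $r$ inequalities. If the points $x^j$ lie in $K$ and the affine functions $L_i$ are nonnegative on $K$, then $\operatorname{rk}_+(L_i(x^j))_{ij}\le r+1$.

## 4 Parity inequalities

In this section we define the matrix behind all our bounds.

**Definition 2 (Bands).** Let $k\ge3$ be odd. The *band* $B_k$ is the $k\times k$ grid with $k$ additional *seam edges*. In the *cylindrical* band they join $(i,k)$ to $(i,1)$. In the *twisted* band they join $(i,k)$ to $(k+1-i,1)$.

Color $(i,j)$ by the parity of $i+j$. Grid edges join different colors and seam edges join equal colors. Unless stated otherwise, everything below holds for both kinds of band.

**Definition 3 (Parity matrix).** Let $N=B_k$ and $Q=k^3$. The columns of $M_k$ are the vectors $z\in\{0,\dots,Q-1\}^{E(N)}$. Its rows are the triples $(U,y,b)$ such that

- $U\subseteq V(N)$ and $N-U$ is bipartite,
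- $y\in\{0,\dots,Q\}^{\delta(U)}$ and $b_v\in\{0,\dots,Q\deg v\}$ for $v\in U$,
- $b(U)+y(\delta(U))$ is odd.

The entries are
$$M_k(U,y,b;z)=\sum_{v\in U}|\partial z(v)-b_v|+\sum_{c\in\delta(U)}|z_c-y_c|-1. \tag{1}$$

For every integer vector $z$, the number $\sum_{v\in U}\partial z(v)+z(\delta(U))$ is even. Hence (1) is nonnegative for every integer $z$. The entries of $M_k$ are at most $6k^5$.

A cut provides vectors with even degrees. The next lemma shows that a single additional parity condition lets such vectors behave like $2z$.

**Lemma 1 (Parity inequality).** Let $w\in\mathbb Z^{E(N)}$. Suppose that every $\partial w(v)$ is even and that the sum of $w$ over the seam is even. Then every row satisfies
$$\sum_{v\in U}|\partial w(v)-2b_v|+\sum_{c\in\delta(U)}|w_c-2y_c|\ \ge\ 2 .$$

*Proof.* Summing $\partial w$ over one color class counts each grid edge once and each seam edge zero or two times. Hence $w(E(N))$ is even. Also $w(\delta(U))$ is even, so the left-hand side is even.

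Suppose it is zero. Then $w(E(U))=b(U)-y(\delta(U))$ is odd. All edges of $\delta(U)$ have even value, so the edges of odd value in $N-U$ form a subgraph with even degrees. This subgraph is bipartite and thus has an even number of edges. Therefore $w(E(N))$ is odd, a contradiction. ∎

### 4.1 Elementary gadgets

Two gadgets express absolute values by affine functions.

For a sequence of edges $P=(e_1,\dots,e_\ell)$ and $0\le j\le\ell$, let
$$\lambda(P,j)=\sum_{i\le j}(1-x_{e_i})+\sum_{i>j}x_{e_i}.$$
For binary $x$ we have $\lambda(P,j)\ge|x(P)-j|$. Equality holds if $P$ is *sorted*, i.e. its ones precede its zeros.

A *comparator* is a wheel with hub $u$ and rim $p,q,p',q'$, in this cyclic order. Its *penalty* is
$$\Pi=\big(2-\sigma_u(\sigma_{p'}-\sigma_p)\big)\big(2-\sigma_u(\sigma_q+\sigma_{q'})\big).$$
After expansion only products along edges of the wheel remain, so $\Pi$ is affine in $x$. It is either zero or at least four.

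If $\Pi=0$, then $\sigma_p\ne\sigma_{p'}$ or $\sigma_q=\sigma_{q'}$. In both cases the paths $pqp'$ and $pq'p'$ contain equally many cut edges. Conversely, any spins on $p,q,p'$ can be extended so that $\Pi=0$ and $pq'p'$ is sorted. Take $\sigma_{q'}=\sigma_u=\sigma_q$ if $\sigma_p=\sigma_{p'}$, and $\sigma_{q'}=\sigma_u=\sigma_{p'}$ otherwise.

**Lemma 2 (Cuts).** There is a graph $G$ with $O(k^8)$ vertices, a cut $x^z$ for each column, and an affine function $L_\omega$ for each row $\omega$, such that
$$L_\omega\ge2\ \text{ on }\mathsf{CUT}(G),\qquad L_\omega(x^z)=2M_k(\omega;z)+2 .$$
The coefficients of $L_\omega$ are polynomially bounded integers. For the twisted band, $G$ is projective-planar. For the cylindrical band, $G$ has an edge $e_0$ such that $G-e_0$ is planar and $x^z_{e_0}=0$ for all $z$.

The proof of Lemma 2 subdivides the dual of the band and draws a sorting network into each face. Matchings need no doubling.

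**Lemma 3 (Matchings).** For the cylindrical band there is a planar graph $H$ of maximum degree three with $O(k^8)$ vertices, a matching $x^z$ for each column, and an affine function $L_\omega$ for each row. They satisfy $L_\omega\ge1$ on all matchings of $H$ and $L_\omega(x^z)=M_k(\omega;z)+1$.

## 5 Nonnegative rank

Throughout this section $n$ is a sufficiently large odd integer, and
$$m=n^{22},\qquad k=n(2m+1).$$
Let $N=B_k$, and let $C=B_n$ be the band of the same kind. We show that a small factorization of $M_k$ would give a simple representation of a parity problem on $C$, and that no such representation exists.

### 5.1 Lanes

Divide $N$ into square *areas* of side $2m+1$, indexed by the vertices of $C$. Two areas are joined by edges exactly when their indices are adjacent in $C$. Partition $E(N)$ into sets $Z_v$, $v\in V(C)$. An edge inside an area belongs to that area, and an edge between two areas is assigned to one of them.

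Each edge $e=uv$ of $C$ has $m$ *lanes*, indexed by an *offset* $j\in\{1,\dots,m\}$. If $e$ is horizontal or a seam edge, lane $j$ runs along row $2j$ of area $u$ and continues straight through area $v$. Its first and last vertices are omitted. Vertical lanes are defined by columns in the same way, except that an end in the first or last row of $N$ is kept.

A lane *reads* the edges of $N$ that have an end on it. Two properties are immediate.

**(L1)** Different lanes of the same edge read disjoint sets.

**(L2)** An edge of $Z_v$ is read only by lanes of edges incident with $v$.

Let $a\in\{1,\dots,m\}^{E(C)}$ choose one lane per edge. Let $U(a)$ be the set of vertices on these lanes and $R(a)$ the set of edges they read. Within each area, every horizontal lane crosses every vertical lane.

The lanes in the first column of areas therefore contain a path from the first to the last row of $N$. This path separates the first from the last column of the grid. Swapping the colors on one side shows that $N-U(a)$ is bipartite.

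In each area $v$, choose a crossing of two lanes as its *junction*. Join it within the lanes of the area to each place where a lane leaves the area. Make these choices depend only on the offsets of edges at $v$. Every edge $e=uv$ of $C$ then determines a path between the junctions of $u$ and $v$.

The junction of $v$ has the same color as $v$, and the path uses a seam edge exactly when $e$ is one. Hence the path has odd length. Let $\pi_e(a)$ assign $+1,-1,\dots,+1$ to its edges and zero to all other edges. For $\xi\in\mathbb Z^{E(C)}$ define the *shift*
$$s(a,\xi)=\sum_e\xi_e\,\pi_e(a).$$
It is supported on $E(U(a))$ and satisfies $\|s\|_\infty\le4\|\xi\|_\infty$. The value of $\partial s$ is $\partial\xi(v)$ at the junction of $v$ and zero elsewhere. Moreover:

**(L3)** On $Z_v$, the shift depends only on the values $a_e,\xi_e$ of edges $e$ incident with $v$.

Fix a vertex $o$ of $C$. For $y\in\{0,\dots,Q-1\}^{E(N)}$ define the row
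$$\omega(a,y)=\big(U(a),\ y|_{\delta(U(a))},\ b\big),$$
where $b$ equals $\partial y$ on $U(a)$, increased by one at the junction of $o$. This row depends on $y$ only through $R(a)$. Whenever $y+s(a,\xi)$ is a column, (1) gives
$$M_k\big(\omega(a,y);\,y+s(a,\xi)\big)=f(\xi):=\|\partial\xi-\mathbb 1_o\|_1-1 . \tag{2}$$

### 5.2 Conical juntas

**Definition 4 (Conical junta).** A *conical junta* is a finite sum of nonnegative functions of $\xi$, each of which depends on at most $n/100$ coordinates.

In the next lemma, $y$, $z$ and the shift are taken modulo $Q$, and $d=\lfloor n/700\rfloor$.

**Lemma 4 (Lifting).** Let $\alpha(a,y)$ and $\beta(z)$ take values in $[0,1]$, where $\alpha$ depends on $y$ only through $R(a)$. For independent uniform $a$ and $y$, let
$$\Phi(\xi)=\mathbb E\big[\alpha(a,y)\,\beta(y+s(a,\xi))\big].$$
Then there is a conical junta $h$ with $|\Phi(\xi)-h(\xi)|\le h(\xi)/1000+2^{1-d}$ for all $\xi$.

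The proof of Lemma 4 fixes the few lanes on which $\alpha$ is concentrated. A moment estimate then shows that the shift on all distant lanes has almost no effect.

**Lemma 5 (Junta bound).** Let $D=10^5n^4$. No conical junta $h$ satisfies $|h(\xi)-f(\xi)-\tfrac14|\le\tfrac1{100}$ for all $\xi$ with $\|\xi\|_\infty\le D$ and $f(\xi)\le4$.

**Theorem 1 (Parity matrix).** The matrix obtained by adding $\frac14$ to every entry of $M_k$ has nonnegative rank greater than $2^{n/1000}$.

*Proof.* Suppose it equals $\sum_{i=1}^r\alpha_i(\omega)\beta_i(z)$ with nonnegative factors and $r\le2^{n/1000}$. Its entries are at most $T=7k^5$, so we can scale the factors to have $\alpha_i\le1$ and $\beta_i\le T$.

Call $(a,y)$ *interior* if $4D\le y_c\le Q-1-4D$ for all $c\in R(a)$. The probability $q$ of this event is at least $1-16Dk^2/Q\ge0.999$.

Apply Lemma 4 to $\beta_i/T$ and to the function that equals $\alpha_i(\omega(a,y))$ on interior pairs and zero elsewhere. Let $h$ be $T$ times the sum of the resulting juntas. For interior pairs and $\|\xi\|_\infty\le D$, no coordinate of $y+s(a,\xi)$ wraps around modulo $Q$. Thus (2) gives
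$$\big|q\,(f(\xi)+\tfrac14)-h(\xi)\big|\le h(\xi)/1000+rT2^{1-d}.$$
The last term is below $1/1000$ for large $n$. If $f(\xi)\le4$, it follows that $h(\xi)\le4.26$ and $|h(\xi)-f(\xi)-\frac14|\le\frac1{100}$. This contradicts Lemma 5. ∎

## 6 Lower bounds

To reach the toroidal grid itself we need one more observation.

**Lemma 6 (Toroidal minors).** There is a constant $c_0$ such that every graph on $p$ vertices that is planar after deleting one edge is a minor of the $t\times t$ toroidal grid for all $t\ge c_0p$.

**Theorem 2 (Max-cut).** For every sufficiently large $t$, there is a graph $G$ of each of the following kinds:

(a) a graph on at most $t$ vertices that is planar after deleting one edge,

(b) a projective-planar graph on at most $t$ vertices,

(c) the $t\times t$ toroidal grid,

with this property. For every relaxation $K$ of $\mathsf{CUT}(G)$ of size less than $2^{t^{1/200}}$, there are integer weights $\theta$ of absolute value $t^{O(1)}$ such that
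$$\inf_{x\in K}\langle\theta,x\rangle<\min_{x\in\mathsf{CUT}(G)}\langle\theta,x\rangle-1 .$$

*Proof.* The graphs of Lemma 2 have $O(n^{184})$ vertices. Choose an odd $n=\Theta(t^{1/184})$ so that they have at most $t/c_0$ vertices, where we may assume $c_0\ge1$. For large $t$, the size $r$ of $K$ satisfies $r+1\le2^{n/1000}$.

For (a) and (b), take the graph of Lemma 2. Suppose $L_\omega\ge\frac32$ on $K$ for all rows. By Fact 1, the matrix
$$L_\omega(x^z)-\tfrac32=2\big(M_k(\omega;z)+\tfrac14\big)$$
has nonnegative rank at most $r+1$. This contradicts Theorem 1. Hence some $L_\omega$ takes a value below $\frac32$ on $K$, while it is at least $2$ on all cuts. Let $\theta$ be twice its linear part.

For (c), Lemma 6 gives a model of the graph $G'$ from (a) in the grid. Let $E_0$ consist of spanning trees of the branch sets, and let $E_1$ represent the edges of $G'$. Intersect $K$ with the equations $x_e=0$ for $e\in E_0$ and project onto $E_1$. The result is a relaxation of $\mathsf{CUT}(G')$ of no larger size, so (a) supplies weights $\theta'$.

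Put $\theta'$ on $E_1$, the weight $\|\theta'\|_1+1$ on $E_0$, and zero elsewhere. Optimal cuts of the grid avoid $E_0$, so the optimum is that of $G'$. The cheap point of the projection lifts to a point of $K$ with the same cost. ∎

**Corollary 1 (Surfaces).** Let $\Sigma$ be a closed surface. The graphs embeddable in $\Sigma$ have exact max-cut relaxations of polynomial size if and only if $\Sigma$ is the sphere.

*Proof.* For the sphere this is [2]. Every other orientable surface admits all toroidal graphs, and every non-orientable surface admits all projective-planar graphs. Apply Theorem 2. ∎

Reduced cost fixing and probing certify $x_e=1$ by showing that all points of a relaxation with $x_e=0$ cost at least as much as a known cut. The next result defeats such certificates even when an optimal cut is known.

**Corollary 2 (Persistency).** Let $G$ be as in Theorem 2(a) or (c), and let $K$ be a relaxation of size less than $2^{t^{1/200}}$. There are an edge $e$ and integer weights of absolute value $t^{O(1)}$ such that

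(i) $x_e=1$ in every optimal cut, and

(ii) $K$ contains a point with $x_e=0$ whose cost is below the optimum.

*Proof.* In case (a), let $e=e_0$. The set $K\cap\{x_e=0\}$ contains all cuts $x^z$. The preceding proof therefore gives a point $\bar x$ in this set and a row with $L_\omega(\bar x)<\frac32$.

Let $\theta$ be four times the linear part of $L_\omega$. Then $\bar x$ is cheaper by more than two than every cut with $x_e=0$. Change $\theta_e$ so that the best cut with $x_e=1$ is cheaper by exactly one than the best cut with $x_e=0$. Both claims follow. They transfer to case (c) through the same minor model as before. ∎

**Theorem 3 (Planar matchings).** For every sufficiently large $t$, there is a planar graph of maximum degree three on at most $t$ vertices whose matching polytope has no exact relaxation of size less than $2^{t^{1/200}}$.

*Proof.* Take the graph of Lemma 3 with an odd $n=\Theta(t^{1/184})$. On an exact relaxation, the functions $L_\omega-\frac34$ are nonnegative. Their values at the matchings $x^z$ are $M_k(\omega;z)+\frac14$. Apply Fact 1 and Theorem 1. ∎

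## 7 Conclusion

We have shown that exact linear programs of polynomial size for max-cut exist on the sphere and on no other closed surface. One edge added to a planar graph already forces superpolynomial size, and the obstruction extends to certificates for single persistent variables. The same matrix rules out small formulations of planar matching polytopes.

We have not optimized the exponent. The toroidal grid has treewidth $O(t)$ and hence an exact relaxation of size $2^{O(t)}$, so a large gap remains. Our argument does not cover semidefinite relaxations.

## A Proofs

### Proof of Lemma 2

Embed the cylindrical band in the sphere, with a face $\top$ along its first row and a face $\bot$ along its last row. Embed the twisted band in the projective plane, where $\top=\bot$. Take the dual graph and replace the edge dual to $c\in E(N)$ by a path $P_c$ with $2Q$ edges. The paths of the seam edges form a walk from $\top$ to $\bot$.

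The face corresponding to $v\in V(N)$ is bounded by a closed walk $u_0,\dots,u_\ell$ with $\ell=2Q\deg v$. To *apply a comparator* at position $0<i<\ell$, draw a new path $u_{i-1}u_i'u_{i+1}$ inside the face. Add a hub in the enclosed quadrilateral, and replace $u_i$ by $u_i'$ in the walk.

Apply comparators at positions $1,\dots,\ell-1$, and repeat this $\ell$ times, as in bubble sort. Call the final walk $O_v$. In the cylindrical case, finally add the edge $e_0=\top\bot$. The resulting graph $G$ has $O(k^2Q^2)=O(k^8)$ vertices and the stated embedding properties.

For a row $\omega=(U,y,b)$, let
$$L_\omega=\sum_{v\in U}\lambda(O_v,2b_v)+\sum_{c\in\delta(U)}\lambda(P_c,2y_c)+\sum_{\text{comparators}}\Pi+2x_{e_0},$$
omitting the last term in the twisted case.

Consider any cut. All terms are nonnegative, so $L_\omega\ge2$ if some penalty is positive or $e_0$ is cut. Otherwise put $w_c=x(P_c)$. The comparators preserve the number of cut edges, so $x(O_v)=\partial w(v)$. This number is even because $O_v$ is closed. The sum of $w$ over the seam is even because $\top$ and $\bot$ have equal spins. Lemma 1 now gives $L_\omega\ge2$.

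For a column $z$, give spin $+1$ to all vertices of the original dual graph and cut the first $2z_c$ edges of each $P_c$. Extend the spins through the comparators so that each one sorts at zero penalty. Then every $P_c$ and every $O_v$ is sorted, with $2z_c$ and $2\partial z(v)$ cut edges, respectively. Hence $L_\omega(x^z)=2M_k(\omega;z)+2$. ∎

### Proof of Lemma 3

For $v\in V(N)$, take an $\ell\times\ell$ grid with $\ell=Q\deg v$ and direct its edges downward and leftward. Split each grid vertex into an adjacent *in-vertex* and *out-vertex*, which receive its incoming and outgoing edges, respectively. This preserves planarity.

The in-vertices of the top row are the *inputs*. Attach a pendant vertex to each out-vertex of the bottom row. Let $O_v$ be the sequence of pendant edges, from left to right.

In a plane drawing of $N$, replace each vertex by its gadget. Replace each edge $c$ by a sequence $P_c$ of $Q$ parallel edges between distinct inputs, following the cyclic orders of the drawing. Forget all directions. The resulting graph $H$ is planar, has maximum degree three, and has $O(k^8)$ vertices. Let
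$$L_\omega=\sum_{v\in U}\lambda(O_v,b_v)+\sum_{c\in\delta(U)}\lambda(P_c,y_c)+\sum_{u\text{ not pendant}}\big(1-\partial x(u)\big).$$

A matching that misses a non-pendant vertex has $L_\omega\ge1$. For any other matching put $z_c=x(P_c)$. Each gadget has equally many in-vertices and out-vertices, and its internal edges join one of each. Hence $x(O_v)=\partial z(v)$. Since (1) is nonnegative for all integer $z$, again $L_\omega\ge1$.

For a column $z$, select the first $z_c$ edges of every $P_c$. In each gadget, route the $j$-th selected input down to row $j$, left to column $j$, and down to the pendant edge. These directed paths are vertex-disjoint. Select their grid edges and pendant edges, together with the splitting edges of all unused grid vertices.

The result is a matching that covers all non-pendant vertices and sorts every $P_c$ and $O_v$. Thus $L_\omega(x^z)=M_k(\omega;z)+1$. ∎

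### Proof of Lemma 4

Put $\kappa=2^{16}$. For $I\subseteq E(C)$, let $J(I)$ be the set of edges that share an end with an edge of $I$. Then $I\subseteq J(I)$ and $|J(I)|\le7|I|$. Let $R(a_I)$ be the set of edges read by the chosen lanes of $I$. By (L2) and (L3), the shift on $R(a_I)$ depends only on the values of $a$ and $\xi$ on $J(I)$.

**Cells.** A *state* consists of a set $I$, offsets $a_I$, values $\xi^*$ on $J(I)$, and values $z^*$ on $R(a_I)$. Its *cell* $\mathcal E$ is the set of pairs $(a,y)$ that have these offsets and satisfy
$$y+s(a,\xi^*)=z^*\quad\text{on }R(a_I).$$
Call the offsets outside $I$ and the coordinates outside $R(a_I)$ *free*. The free offsets and the free coordinates of $y$ parametrize $\mathcal E$.

Let $I'\ne\varnothing$ be disjoint from $I$. An *$I'$-event* is a subset of $\mathcal E$ obtained by prescribing $a_{I'}$ and the free coordinates of $y$ in $R(a_{I'})$. A nonnegative function $\gamma$ supported on $\mathcal E$ is *spread* if every such event $\mathcal H$ satisfies
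$$\mathbb E[\gamma\mid\mathcal H]\le\kappa^{|I'|}\,\mathbb E[\gamma\mid\mathcal E]. \tag{3}$$

**Decomposition.** We build a tree whose nodes carry a state and a function supported on its cell. The root carries the empty state and $\alpha$. A node with $|I|>d$ is *truncated* and is not processed.

At any other node, start with its function $\gamma$. While (3) fails, choose a violating $I'$-event $\mathcal H$, split off the *piece* $\gamma\mathbb 1_{\mathcal H}$, and replace $\gamma$ by $\gamma(1-\mathbb 1_{\mathcal H})$. Each step shrinks the support. The spread function that remains is a *leaf* with the state of the node.

Each piece gives rise to children. Let $I''=I\cup J(I')$, and consider any extension of $\xi^*$ to $J(I'')$. The cells of the states that have the set $I''$, use this extension, and extend the current state form a partition of $\mathcal E$. Each of these cells determines both $z$ and the shift on $R(a_{I'})$, and hence determines $y$ there. It is therefore contained in $\mathcal H$ or disjoint from it. The children are the cells contained in $\mathcal H$, each with the restriction of the piece.

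All functions in the tree take values in $[0,1]$ and depend on $y$ only through $R(a)$. For a given $\xi$, call a node or leaf *consistent* if its values $\xi^*$ agree with $\xi$ modulo $Q$. The functions of the consistent leaves and the consistent truncated nodes sum to $\alpha$.

**Truncated nodes.** Fix $\xi$. Give a node with cell $\mathcal E$ and function $\gamma$ the weight
$$2^{|I|}\big(\Pr[\mathcal E]\;\mathbb E\gamma\big)^{1/2}.$$
We claim that the weights of the consistent children of a consistent node sum to at most its own weight.

Let $\mu_j$ be the expectation of the $j$-th piece. Let $\nu_j$ be the expectation of the function just before this piece is split off, so that $\nu_{j+1}=\nu_j-\mu_j$. The failure of (3) gives
$$\Pr[\mathcal H]\le\Pr[\mathcal E]\,\kappa^{-|I'|}\mu_j/\nu_j .$$
By the Cauchy–Schwarz inequality, the consistent children of this piece have total weight at most
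$$2^{|I|+7|I'|}\big(\Pr[\mathcal H]\,\mu_j\big)^{1/2}
\le2^{|I|}\Pr[\mathcal E]^{1/2}\frac{\mu_j}{2\sqrt{\nu_j}}
\le2^{|I|}\Pr[\mathcal E]^{1/2}\big(\sqrt{\nu_j}-\sqrt{\nu_{j+1}}\big).$$
Summing over $j$ proves the claim.

The root has weight at most one. Since $\mathbb E\gamma\le\Pr[\mathcal E]$, a truncated node has expectation at most $2^{-d}$ times its weight. Thus the consistent truncated nodes contribute at most $2^{-d}$ to $\Phi(\xi)$.

**Leaves.** Fix a consistent leaf with function $\gamma\ne0$. Let $\mu=\mathbb E\gamma$ and $\rho=\mathbb E[\gamma\mid\mathcal E]$. Let the free offsets be uniform, and let $z$ be independent and uniform subject to $z=z^*$ on $R(a_I)$. Define
$$g(a,z)=\gamma(a,z-s(a,\xi))/\rho,\qquad A(z)=\mathbb E_a\,g(a,z).$$
The pair $(a,z-s(a,\xi))$ is uniform on $\mathcal E$, so the leaf contributes $\mu\,\mathbb E[A\beta]$ to $\Phi(\xi)$. We show that
$$\|A-1\|_n\le1/2000, \tag{4}$$
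where $\|F\|_n=(\mathbb E|F|^n)^{1/n}$.

Let $z_v$ denote the free coordinates in $Z_v$. For $X\subseteq V(C)$, let $a_X$ denote the free offsets of the edges with an end in $X$. Put
$$g_X=\sum_{Y\subseteq X}(-1)^{|X\setminus Y|}\,\mathbb E\big[g\ \big|\ a_X,\ (z_v)_{v\in Y}\big].$$
By inclusion–exclusion, $A=\sum_X\mathbb E_{a_X}g_X$, and the term for $X=\varnothing$ equals one.

Given $a_X$, the shift is known on $Z_v$ for all $v\in X$. Conditioning on $z_v$ is then the same as conditioning on the free coordinates of $y$ in $Z_v$. Those that are not read do not affect $\gamma$. The others are read by lanes of the at most $4|X|$ free edges at $X$. By (3), each conditional expectation above is at most $\kappa^{4|X|}$. Hence
$$|g_X|\le(2\kappa^4)^{|X|}. \tag{5}$$
Moreover, for each $v\in X$, the function $g_X$ has mean zero in $z_v$. It depends on $z_v$ only through the coordinates read by the free lanes at $v$.

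Next we show that averaging the offsets at one vertex shrinks such a function. Let $F$ be a function of $z_v$ and of the free offsets $a_1,\dots,a_\ell$ at $v$, where $\ell\le4$. Suppose that, for each choice of offsets, $F$ has mean zero and depends only on the coordinates they read. We claim
$$\|\mathbb E_aF\|_n\le\eta\,\|F\|_n,\qquad\eta=16\sqrt{n/m}. \tag{6}$$

For fixed offsets, let $F_i$ be the conditional expectation of $F$ given the coordinates read by the first $i$ lanes. Then $F_0=0$ and $F_\ell=F$. The differences $\Delta_i=F_i-F_{i-1}$ satisfy $\|\Delta_i\|_n\le2\|F\|_n$.

Fix all offsets except $a_i$, and fix the coordinates read by the first $i-1$ lanes. By (L1), the $m$ values of $a_i$ give independent random variables $\Delta_i$ of mean zero. For any independent mean-zero variables $Y_1,\dots,Y_m$, symmetrization and Khintchine's inequality give
$$\mathbb E\Big|\frac1m\sum_jY_j\Big|^n\le\Big(2\sqrt{n/m}\Big)^n\frac1m\sum_j\mathbb E|Y_j|^n .$$
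Averaging over the fixed data and applying Jensen's inequality yields $\|\mathbb E_a\Delta_i\|_n\le4\sqrt{n/m}\,\|F\|_n$. Summing over $i$ proves (6).

Every $X$ contains an independent set of $C$ of size at least $|X|/5$. Its vertices share no offsets. We can therefore apply (6) at these vertices one after another, each time with all other variables fixed. Together with (5), this gives
$$\|\mathbb E_{a_X}g_X\|_n\le(2\kappa^4\eta^{1/5})^{|X|}.$$
Consequently $\|A-1\|_n\le(1+2\kappa^4\eta^{1/5})^{n^2}-1$. Since $\eta^{1/5}=O(n^{-2.1})$, inequality (4) holds for large $n$.

**The junta.** Let $\bar\beta$ be the mean of $\beta$ subject to $z=z^*$ on $R(a_I)$. This number depends only on the leaf. By Hölder's inequality and (4),
$$|\mathbb E[A\beta]-\bar\beta|\le\frac{\bar\beta^{\,1-1/n}}{2000}\le\frac{\bar\beta}{1000}+2^{-n}.$$
The last step distinguishes whether $\bar\beta\ge2^{-n}$.

Let $h(\xi)$ be the sum of $\mu\bar\beta$ over the leaves consistent with $\xi$. Consistency of a leaf depends on at most $7d\le n/100$ coordinates, so $h$ is a conical junta. The values $\mu$ of the consistent leaves sum to at most one. Hence $|\Phi-h|\le h/1000+2^{-n}+2^{-d}$, which proves the lemma. ∎

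### Proof of Lemma 5

**Prescribing degrees.** In a connected non-bipartite graph, let $F$ consist of a spanning tree and one edge that closes an odd cycle. For every integer vector $r$ on the vertices with even sum, there is a unique integer vector $\zeta$ supported on $F$ with $\partial\zeta=r$. It satisfies
$$\|\zeta\|_\infty\le2\|r\|_1. \tag{7}$$

To see this, solve the equations on the tree at all vertices except a root on the cycle. The values used are at most $\|r\|_1$ in absolute value. The remainder at the root is even and obeys the same bound. Add half of it with alternating signs around the cycle. Uniqueness follows by eliminating leaves and using that the cycle is odd.

Fix such a set $F$ in $C$. For a tuple $\mathbf v=(v_1,\dots,v_\ell)$ of vertices with $\ell\in\{1,3,5\}$ and for $\varphi\in\mathbb Z^{E(C)\setminus F}$, let $\xi(\mathbf v,\varphi)$ be the unique extension of $\varphi$ with
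$$\partial\xi=\mathbb 1_o+\mathbb 1_{v_1}+\dots+\mathbb 1_{v_\ell}.$$
Repeated vertices are allowed. We have $f(\xi(\mathbf v,\varphi))=\ell-1$. Put $\Lambda=4000n^2$. If $\|\varphi\|_\infty\le\Lambda+16$, then (7) gives $\|\xi(\mathbf v,\varphi)\|_\infty\le D$.

**One summand.** Let $h'\ge0$ depend only on a set $J$ of at most $n/100$ edges. Call a row or column of the grid *touched* if it contains an edge of $J$. Let $W$ be the set of vertices whose row and column are both touched. Then $\varepsilon:=|W|/n^2\le10^{-4}$.

At most $3|J|<n$ seam edges belong to $J$ or have an end in a touched row. The untouched rows and columns, together with any other seam edge, form a connected non-bipartite graph. It has vertex set $V(C)\setminus W$ and avoids $J$.

Define
$$S(\mathbf v)=\sum_{\|\varphi\|_\infty\le\Lambda}h'(\xi(\mathbf v,\varphi)),\qquad S^+(\mathbf v)=\sum_{\|\varphi\|_\infty\le\Lambda+16}h'(\xi(\mathbf v,\varphi)).$$
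Let $\mathbf v$ be a triple. Let $\mathbf v'$ have length one or five and the same multiset of entries in $W$. Their prescribed degrees differ by a vector that vanishes on $W$, has even sum, and has $\ell_1$-norm at most eight.

By (7), this difference equals $\partial\zeta$ for some $\zeta$ that vanishes on $J$ and satisfies $\|\zeta\|_\infty\le16$. Adding $\zeta$ preserves $h'$ and maps the terms of $S(\mathbf v)$ injectively to terms of $S^+(\mathbf v')$. Hence
$$S(\mathbf v)\le S^+(\mathbf v'). \tag{8}$$

For $j\le3$ and a $j$-tuple in $W$, take the maximum of $S$ over all triples whose entries in $W$ are exactly these. Let $\tau_j$ be the average of this maximum over $W^j$, or zero if there is no such tuple. Write $\mathbb E_\ell$ for the average over all $\ell$-tuples of vertices. By (8),
$$\begin{aligned}
\mathbb E_3S&\le(1-\varepsilon)^3\tau_0+3\varepsilon(1-\varepsilon)^2\tau_1+3\varepsilon^2(1-\varepsilon)\tau_2+\varepsilon^3\tau_3,\\
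\mathbb E_1S^+&\ge(1-\varepsilon)\tau_0+\varepsilon\tau_1,\\
\mathbb E_5S^+&\ge10\varepsilon^2(1-\varepsilon)^3\tau_2+10\varepsilon^3(1-\varepsilon)^2\tau_3 .
\end{aligned}$$
Since $0.3/(1-\varepsilon)^2\le0.31$, we obtain
$$\mathbb E_3S\le3\,\mathbb E_1S^++0.31\,\mathbb E_5S^+. \tag{9}$$

**Summation.** Suppose a conical junta $h$ as in the statement exists. Sum (9) over its summands and divide by the number of vectors $\varphi$ in the smaller box. The larger box exceeds it in size by a factor of at most
$$\Big(1+\frac{32}{2\Lambda+1}\Big)^{2n^2}\le1.01 .$$
The values of $h$ are at least $2.24$ for triples, at most $0.26$ for single vertices, and at most $4.26$ for five-tuples. Therefore
$$2.24\le1.01\,(3\cdot0.26+0.31\cdot4.26)<2.13,$$
a contradiction. ∎

### Proof of Lemma 6

Let $uv$ be the deleted edge. The remaining planar graph has a visibility representation of width and height $O(p)$ with $u$ at the top [23]. It is therefore a minor of a square grid of side $O(p)$ in which the branch set of $u$ meets the top row.

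Enlarge the grid so that it has odd side, its center lies in the branch set of $v$, and its outer ring is unused. Extend the branch set of $u$ upward to include the outer ring.

A square grid of side $2\ell+1$ is a minor of the product of a cycle of length $4(2\ell+1)$ and a path on $\ell+1$ vertices. Index the positions on the cycle by a side of the square and an offset in $\{-\ell,\dots,\ell\}$. In the $j$-th cycle, for $0\le j\le\ell$, contract the positions with offset of absolute value at least $j$ into the corresponding corners. This gives the $j$-th ring around the center and retains all edges between consecutive rings.

The first cycle becomes the center and the last becomes the outer ring. In a toroidal grid these two cycles are also joined by a wrap-around edge, which supplies $uv$. Every larger toroidal grid contains this one as a minor. ∎
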